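\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hy}[1]{(\textsc{h}_{#1})}
\newcommand{\oo}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Bounding functions and regularity]{Bounding functions and the regularity of harmonic maps and $p$-Laplacian systems}
\author{Claude}
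\date{Autonomous unpublished manuscript}

\subjclass{58E20, 35B65, 35J47, 35J92.}
\keywords{Weakly harmonic maps, convex supporting sets, bounding functions, Nagumo condition, $p$-Laplacian systems, measurable coefficients.}

\begin{abstract}
We prove that a weakly harmonic map is smooth whenever its image lies in a compact set which carries a single strictly convex function. The domain has any dimension $n$, and the map is not assumed to be stationary or minimizing. The proof carries the method of bounding functions from ordinary differential equations to elliptic systems. It also applies to $p$-harmonic maps if $(n-1)|p-2|<p$. In the same range we obtain H\"older continuity for vector $p$-Laplacian systems with measurable coefficients, under the optimal smallness condition on a right-hand side of natural growth.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

This paper deals with the regularity of weak solutions of the harmonic map system and, more generally, of systems of the form
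\begin{equation}\label{eq-intro}
\dv\bigl(A(x,u,\nabla u)\nabla u\bigr)=f(x,u,\nabla u),\qquad |f|\le b|\nabla u|^{p},
\end{equation}
where $u\colon\Omega\subseteq\R^n\to\R^N$ and $A$ is a scalar comparable to $|\nabla u|^{p-2}$. Our main question is whether one convex function on the target is enough to exclude singularities.

A compact subset $K$ of a Riemannian manifold is \emph{convex supporting} if a neighborhood of $K$ carries a $\mathcal C^2$-function with positive definite Hessian. Gordon \cite{Go} showed that a smooth harmonic map from a closed manifold into such a set is constant. Weak solutions are harder to control. They are smooth for $n=2$ (see \cite{He}), but for $n\ge3$ Rivi\`ere \cite{Ri} constructed weakly harmonic maps into a sphere which are nowhere continuous.

Hildebrandt, Kaul and Widman \cite{HKW} proved regularity for maps into a regular ball, for instance a compact part of an open hemisphere (see also \cite{GH}). Jost, Xin and Yang \cite{JXY} reached compact subsets of the complement of a half-equator, and also allowed rough metrics on the domain. All these proofs shrink the image step by step. As explained in the introduction of \cite{JXY}, such a scheme cannot be run with one convex function: it needs a family of them, with minima at prescribed points. Such a family may not exist on a convex supporting set (Example~\ref{ex-par}). For \emph{stationary} maps one function is enough, by the work of Lin \cite{Li}, but that theory rests on the monotonicity formula, which general weak solutions do not satisfy. To our knowledge, the regularity of weakly harmonic maps into convex supporting sets has remained open for $n\ge3$.

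We settle this question affirmatively in every dimension (Theorem~\ref{th-maps}). The result also holds for weakly $p$-harmonic maps, provided that
\begin{equation}\label{eq-range}
(n-1)\,|p-2|<p .
\end{equation}
For $p\neq2$, regularity was known for minimizers in regular balls \cite{Fu,GX}, for stationary maps into nonpositively curved targets \cite{GX}, and for weak solutions with sufficiently small range \cite{FR}.

Our second application concerns \eqref{eq-intro} when $A\ge\lambda|\nabla u|^{p-2}$ is only measurable in $x$. For $p=2$, Wiegner \cite{Wi} and Hildebrandt and Widman \cite{HW} proved H\"older continuity under the optimal condition $b\|u\|_\infty<\lambda$. Theorem~\ref{th-sys} extends this to the range \eqref{eq-range}. As far as we know, it is new even for $f=0$, that is, as a De~Giorgi--Nash theorem for the vector $p$-Laplacian, since Uhlenbeck's theory \cite{Uh} requires regular coefficients. Together with the Sobolev embedding, \eqref{eq-range} covers every $p>1$ if $n=2$ and every $p>4/3$ if $n=3$. We do not know whether the restriction on $p$ is necessary.

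The method comes from the theory of bound sets, which goes back to Hartman \cite{Ha} and Mawhin \cite{Ma}, in the form given by Feltrin and Zanolin \cite{FZ} for $(\phi(x'))'=f(t,x,x')$ with $\phi(\xi)=A(\xi)\xi$. They differentiate $\langle\phi(x'),V'(x)\rangle$, which is a positive multiple of the derivative of $V(x)$. In this way a bounding function $V$ controls the solution without any monotonicity of $\phi$. They treat convex sets through the whole field of outer normals, and they keep the bound set condition separate from the Nagumo condition on the derivative. We use all three features. The same differentiation makes $V(u)$ a subsolution. The outer normals become the tilted functions $V+\langle\xi,\cdot\rangle$, and comparing them replaces the weak Harnack inequality, which is not available for $p\ne2$. Finally, a category argument shows that a Nagumo condition is needed only where $u$ is already known to be continuous. This is what removes the stationarity assumption.

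\medskip

Section~\ref{sec-2} contains the two abstract results, Theorems~\ref{th-small} and~\ref{th-main}. Section~\ref{sec-3} applies them to harmonic maps and to \eqref{eq-intro}. Appendix~\ref{app-A} proves a lemma on maximum points of tilted functions. Several ingredients are borrowed. The iteration on level sets is De~Giorgi's, and we run it on spheres following an idea of Bella and Sch\"affner \cite{BS}. Counting disjoint caps of a convex hull is inspired by Li and Wang \cite{LW}, and Lemma~\ref{lem-iso} is a continuous version of the isolation lemma of \cite{MVV}. The shrinking of balls in Theorem~\ref{th-small} follows Caffarelli \cite{Ca}. The category argument is modelled on the continuity principle of potential theory \cite{La}.

We write $B_r(x)$ for open balls in $\R^n$, with $B_r=B_r(0)$. The mean value of $v$ on $B$ is $(v)_B$, and oscillations are understood in the essential sense.

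\section{Main results}\label{sec-2}

Let $\Omega\subseteq\R^n$ be open, with $n\ge2$, and let $1<p<\infty$. In this section $u\in W^{1,p}_{\rm loc}(\Omega,\R^N)$ satisfies $|u|\le M$ and is a weak solution of
\begin{equation}\label{eq-sys}
\dv\bigl(a(x)\nabla u^i\bigr)=f^i,\qquad i=1,\dots,N .
\end{equation}
The $n\times n$ matrix $a$ and the vector $f$ are measurable and may depend on $u$ in any way. Setting $\rho:=|\nabla u|$, we assume that, for constants $0<\lambda\le\Lambda$ and $b\ge0$,
\begin{itemize}[leftmargin=36pt,labelsep=10pt]
\item[$\hy{a}$] $a=0$ where $\rho=0$, and elsewhere $\langle a\zeta,\zeta\rangle\ge\lambda\rho^{p-2}|\zeta|^2$ and $|a\zeta|\le\Lambda\rho^{p-2}|\zeta|$ for all $\zeta\in\R^n$;
\item[$\hy{f}$] $|f|\le b\rho^p$;
\item[$\hy{p}$] $\gamma:=(n-1)|p-2|/p<1$.
\end{itemize}
Integrals involving $\rho^{p-2}$ are taken over $\{\rho>0\}$. By approximation, bounded $W^{1,p}$-functions with compact support are admissible test functions. For $W\in\mathcal C^2(\R^N)$, testing with $\varphi\,W'(u)$ shows that, in the weak sense,
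\begin{equation}\label{eq-chain}
\dv\bigl(a\nabla W(u)\bigr)=\cL W:=\sum_{i,j}W_{ij}(u)\langle a\nabla u^i,\nabla u^j\rangle+\langle W'(u),f\rangle .
\end{equation}
This is the counterpart of the expression which defines bounding functions in \cite{FZ}.

\begin{definition}
We call $V\in\mathcal C^2(\R^N)$ a \emph{bounding function} for $u$ if
\begin{itemize}[leftmargin=36pt,labelsep=10pt]
\item[$\hy{V}$] there is $\kappa>0$ such that $\cL V\ge\kappa\rho^p$ almost everywhere.
\end{itemize}
\end{definition}

Fix a bounding function $V$, and let $L$ be a bound for $|V'|$ on $\{|y|\le M\}$. The numbers $n,N,p,\lambda,\Lambda,b,M,\kappa,L$ are the \emph{data}, and $C,c$ denote positive constants depending only on them. The data do not change under translations and dilations of $x$. Choose $0<\ell\le1/2$ with $b(\sqrt N+1)\ell\le\kappa$, and set
\[
\Xi:=[-\ell,\ell]^N,\qquad V_\xi(y):=V(y)+\langle\xi,y\rangle,\qquad h(\xi;B):=\esssup_B V_\xi(u).
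\]
The function $h(\cdot\,;B)$ is convex and $M$-Lipschitz, and it increases with $B$. We also set
\[
\Theta(x,r):=r^{p-n}\int_{B_r(x)}\rho^p .
\]

In the next three lemmas $B_4\subseteq\Omega$, and $E$ is the essential range of $u$ on $B_4$, a compact set. We abbreviate
\[
h(\xi):=h(\xi;B_4)=\max_E V_\xi,\qquad w_\xi:=h(\xi)-V_\xi(u)\ge0 .
\]

\begin{definition}
Let $\xi\in\Xi$ and $\varepsilon,\delta>0$ with $t:=\varepsilon/\delta\le\ell$. The triple $(\xi,\varepsilon,\delta)$ is a \emph{cap} of depth $\varepsilon$ and slope $t$ if there is a center $y_0\in\R^N$ such that
\[
y\in E,\quad V_\xi(y)>h(\xi)-2\varepsilon\quad\Longrightarrow\quad|y-y_0|\le\delta .
\]
\end{definition}

Fix a smooth $\psi\colon\R^N\to[0,1]$ with $\psi(y)=|y|^2/2$ for $|y|\le1$. To a cap we associate
\[
W(y):=V_\xi(y)+\varepsilon\,\psi\Bigl(\frac{y-y_0}{\delta}\Bigr),\qquad z:=\frac{W(u)-h(\xi)}{\varepsilon}.
\]
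Then $-w_\xi/\varepsilon\le z\le1$ and $\{z>-1\}\subseteq\{w_\xi<2\varepsilon\}$ in $B_4$. We first estimate the energy in a cap, keeping track of the slope.

\begin{lemma}\label{lem-cacc}
Let $k\in[-1,0]$ and $g:=(z-k)_+$. For every Lipschitz function $\eta\ge0$ with compact support in $B_4$,
\begin{equation}\label{eq-cacc}
\int\eta^p g\,|\nabla g|^p\le C\,t^{-|p-2|}\int_{\{g>0\}}|\nabla\eta|^p .
\end{equation}
Moreover,
\begin{equation}\label{eq-energy}
\int_{B_3\cap\{w_\xi\le\varepsilon/2\}}\rho^p\le C\,\varepsilon^p\,t^{-\max\{p,2\}} .
\end{equation}
\end{lemma}

\begin{proof}
Put $P:=\rho/\varepsilon$. On $\{g>0\}$ we have $|u-y_0|\le\delta$, hence $|\nabla g|\le CP$ and
\[
\cL W\ge\bigl(\kappa-b(|\xi|+t)\bigr)\rho^p+\lambda\varepsilon\delta^{-2}\rho^p\ge\lambda\,\varepsilon^{p-1}t^2P^p .
\]
Testing \eqref{eq-chain} with $\eta^pg$ and dividing by $\varepsilon^{p-1}$, we obtain
\begin{equation}\label{eq-I}
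I:=\int\eta^p\bigl(P^{p-2}|\nabla g|^2+t^2gP^p\bigr)\le C\int\eta^{p-1}g\,P^{p-2}|\nabla g|\,|\nabla\eta| .
\end{equation}
Recall that $0\le g\le2$.

Let $p\ge2$. Two applications of Young's inequality bound the right-hand side of \eqref{eq-I} by
\[
\frac I4+C\int\eta^{p-2}g^2P^{p-2}|\nabla\eta|^2\le\frac I2+C\,t^{2-p}\int g^{(p+2)/2}|\nabla\eta|^p .
\]
Thus $I\le Ct^{2-p}\int_{\{g>0\}}|\nabla\eta|^p$. Since $g|\nabla g|^p\le CP^{p-2}|\nabla g|^2$, this gives \eqref{eq-cacc}.

Let $p<2$. From $|\nabla g|\le CP$ we get $P^{p-2}|\nabla g|\le C(P^{p-2}|\nabla g|^2)^{(p-1)/p}$. Then \eqref{eq-I} and Young's inequality give $I\le C\int_{\{g>0\}}|\nabla\eta|^p$. Now \eqref{eq-cacc} follows from
\[
t^{2-p}g^{1-p/2}|\nabla g|^p=\bigl(P^{p-2}|\nabla g|^2\bigr)^{p/2}\bigl(t^2gP^p\bigr)^{1-p/2}\le P^{p-2}|\nabla g|^2+t^2gP^p .
\]

To prove \eqref{eq-energy}, take $k=-1$ and $\eta=1$ on $B_3$. Then $g\ge1/2$ on $\{w_\xi\le\varepsilon/2\}$, and we use the second term of $I$.
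\end{proof}

Next we show that a cap which is occupied on a small set cannot be approached in a smaller ball.

\begin{lemma}\label{lem-growth}
There is $c_1>0$, depending only on the data, with the following property. If a cap satisfies $|\{w_\xi<2\varepsilon\}\cap B_2|\le c_1t^\gamma$, then $h(\xi;B_1)\le h(\xi)-\varepsilon/2$.
\end{lemma}

\begin{proof}
For $j\ge0$ let
\[
k_j:=-\tfrac12-2^{-j-1},\qquad G_j:=(z-k_j)_+^{1+1/p},\qquad m_j:=4c_1t^\gamma\,16^{-(n-1)j}.
\]
For almost every $r\in\oo{1,2}$ the restriction of $z$ to $\partial B_r$ is a Sobolev function, and we let $\sigma_j(r)$ be the surface measure of $\{z>k_j\}\cap\partial B_r$. We construct decreasing measurable sets $T_j\subseteq\oo{1,2}$ of such radii with
\[
|T_j|\ge\tfrac14+2^{-j-1},\qquad \sigma_j\le m_j\ \text{ on }T_j .
\]
The set $T_0$ exists by Chebyshev's inequality.

Given $T_j$, choose $r_j$ so that $S:=T_j\cap\oo{r_j,2}$ has measure $2^{-j-3}$, and put
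\[
\eta(x):=\frac{|\{r\in S\colon r>|x|\}|}{|S|}.
\]
Then $\eta=1$ on $B_{r_j}$, and $|\nabla\eta|$ equals $2^{j+3}$ on the spheres with radius in $S$ and vanishes elsewhere. By \eqref{eq-cacc},
\[
\int_{B_{r_j}}|\nabla G_j|^p\le C\,t^{-|p-2|}2^{jp}m_j .
\]
Removing from $T_j\setminus S$ a set of measure at most $2^{-j-3}$, we obtain a set $T_{j+1}$ of the required measure on which
\[
\int_{\partial B_r}|\nabla G_j|^p\le C\,t^{-|p-2|}2^{j(p+1)}m_j .
\]
Let $r\in T_{j+1}$. On $\partial B_r$ the function $G_j$ vanishes outside a set of measure at most $m_j$, which is less than half of the sphere if $c_1$ is small. The Sobolev--Poincar\'e inequality on $\partial B_r$ and H\"older's inequality yield
\[
\int_{\partial B_r}G_j\le C\,m_j^{\frac1{n-1}}\int_{\partial B_r}|\nabla G_j|\le C\,4^j\,t^{-\frac{\gamma}{n-1}}\,m_j^{1+\frac1{n-1}} .
\]
Since $G_j\ge4^{-j-2}$ on $\{z>k_{j+1}\}$, we find
\[
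\sigma_{j+1}(r)\le C\,16^j\,t^{-\frac{\gamma}{n-1}}\,m_j^{1+\frac1{n-1}}=C(4c_1)^{\frac1{n-1}}m_j\le m_{j+1},
\]
provided that $c_1$ is small. This completes the induction.

The set $T:=\bigcap_jT_j$ has measure at least $1/4$, and $g:=(z+1/2)_+$ vanishes almost everywhere on the spheres with radius in $T$. Let $r_*$ divide $T$ into two halves of equal measure, and apply \eqref{eq-cacc} with $\eta$ built as above from the upper half. The right-hand side is zero, so $g$ is constant in $B_{r_*}$. This constant is zero, because of the lower half of $T$. Hence $w_\xi\ge-\varepsilon z\ge\varepsilon/2$ in $B_1$.
\end{proof}

The convex function $h$ is differentiable at almost every $\xi$, and at such points $\nabla h(\xi)$ is the only maximum point of $V_\xi$ on $E$. We define a probability measure on $E$ by
\[
\nu(Q):=\frac{|\{\xi\in\Xi\colon\nabla h(\xi)\in Q\}|}{|\Xi|}.
\]
The following lemma, proved in Appendix~\ref{app-A}, produces caps from this measure. For a cube $Q$, let $3Q$ be the concentric open cube whose side is three times as long.

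\begin{lemma}\label{lem-iso}
Let $Q\subseteq\R^N$ be a coordinate cube of side $s$ with $\nu(Q)>0$, and let $\varepsilon:=\nu(Q)\,\ell s/(4N)$. Then there is $\xi\in\Xi$ such that every $y\in E$ with $V_\xi(y)>h(\xi)-2\varepsilon$ lies in $3Q$. In particular, $(\xi,\varepsilon,2Ns)$ is a cap of slope $\nu(Q)\,\ell/(8N^2)$.
\end{lemma}

We can now prove our substitute for the weak Harnack inequality. If none of the tilted maxima drops when the ball shrinks, then $u$ is almost constant in measure.

\begin{lemma}\label{lem-conc}
For every $\beta>0$ there is $\varepsilon_0>0$, depending only on $\beta$ and the data, with the following property. If $B_{4r}(x)\subseteq\Omega$ and
\begin{equation}\label{eq-flat}
h(\xi;B_{4r}(x))-h(\xi;B_r(x))\le\varepsilon_0\qquad\text{for all }\xi\in\Xi,
\end{equation}
then there is $y_0$ with $|y_0|\le M$ such that
\begin{itemize}[leftmargin=36pt,labelsep=10pt]
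\item[$(i)$] $(|u-y_0|)_{B_{2r}(x)}\le\beta$;
\item[$(ii)$] $0\le h(\xi;B_{4r}(x))-V_\xi(y_0)\le\beta$ for all $\xi\in\Xi$;
\item[$(iii)$] $\Theta(x,r)\le\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $x=0$, $r=1$ and $\beta\le1$. We use a small parameter $s$, chosen in terms of $\beta$, and then take $\varepsilon_0$ so small that all the caps below have depth greater than $2\varepsilon_0$. By Lemma~\ref{lem-growth} and \eqref{eq-flat}, each of them satisfies
\begin{equation}\label{eq-fat}
|\{w_\xi<2\varepsilon\}\cap B_2|>c_1t^\gamma .
\end{equation}

\smallskip\noindent\textit{Step 1. An approximate corner.}
Divide $\R^N$ into half-open cubes of side $s$. At most $Cs^{-N}$ of them meet $E$. Hence, for small $s$, the family $\mathcal Q$ of cubes with $\nu(Q)\ge s^{N+1}$ carries at least half of the measure $\nu$. For $Q\in\mathcal Q$, Lemma~\ref{lem-iso} gives a cap of depth at least $cs^{N+2}$, and \eqref{eq-fat} gives
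\[
|\{u\in3Q\}\cap B_2|\ge c\,\nu(Q)^\gamma .
\]
The cubes $3Q$ have bounded overlap. Therefore
\[
\frac12\le\sum_{Q\in\mathcal Q}\nu(Q)\le\max_{Q\in\mathcal Q}\nu(Q)^{1-\gamma}\sum_{Q\in\mathcal Q}\nu(Q)^\gamma\le C\max_{Q\in\mathcal Q}\nu(Q)^{1-\gamma}.
\]
By $\hy{p}$, some cube satisfies $\nu(Q)\ge\nu_0$, where $\nu_0>0$ depends on the data but not on $s$.

Pick $y_0\in Q\cap E$. If $\nabla h(\xi)\in Q$, then $h(\xi)\le V_\xi(y_0)+\theta$, where $\theta:=C_0s$ and $C_0$ depends only on the data. So the convex set
\[
\Xi':=\{\xi\in\Xi\colon h(\xi)\le V_\xi(y_0)+\theta\}
\]
has measure at least $\nu_0|\Xi|$. The volume of a convex body is at most its inradius times its surface area, and the surface area of $\Xi'$ is at most that of $\Xi$. Thus $\Xi'$ contains a closed ball of radius $t_0:=\nu_0\ell/N$, with center $\xi_0$, say. For $y\in E\setminus\{y_0\}$, the choice $\xi=\xi_0+t_0(y-y_0)/|y-y_0|$ gives
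\begin{equation}\label{eq-cone}
h(\xi_0)-V_{\xi_0}(y)\ge V_{\xi_0}(y_0)-V_{\xi_0}(y)\ge t_0|y-y_0|-\theta .
\end{equation}
This is also true for $y=y_0$.

\smallskip\noindent\textit{Step 2. Proof of $(i)$.}
Write $w:=w_{\xi_0}$. By \eqref{eq-cone}, for every $\varepsilon\ge\theta$ the triple $(\xi_0,\varepsilon,3\varepsilon/t_0)$ is a cap of slope $t_0/3$. So \eqref{eq-energy} gives
\begin{equation}\label{eq-levels}
\int_{B_3\cap\{w\le\varepsilon\}}\rho^p\le C\varepsilon^p\qquad\text{for all }\varepsilon\ge\theta .
\end{equation}
We have $w\le C$ and $|\nabla w|\le C\rho$. Summing \eqref{eq-levels} over the dyadic levels $\varepsilon=2^j\theta$, we obtain
\[
\int_{B_2}|\nabla F|^p\le C\log\frac1\theta,\qquad\text{where }F:=\Bigl(\log\frac{w+\theta}{3\theta}\Bigr)_+ .
\]
By \eqref{eq-fat} with $\varepsilon=\theta$, the function $F$ vanishes on a subset of $B_2$ of measure at least $c$. Poincar\'e's inequality then gives $\int_{B_2}F^p\le C\log(1/\theta)$. For small $\theta$ we have $F\ge\frac14\log(1/\theta)$ on $\{w>\sqrt\theta\}$, and so
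\begin{equation}\label{eq-meas}
|\{w>\sqrt\theta\}\cap B_2|\le C\Bigl(\log\frac1\theta\Bigr)^{1-p}.
\end{equation}
In view of \eqref{eq-cone}, $(|u-y_0|)_{B_2}\le\omega(s)$, where $\omega$ depends only on the data and $\omega(s)\to0$ as $s\to0$.

\smallskip\noindent\textit{Step 3. Proof of $(ii)$.}
The lower bound holds because $y_0\in E$. Suppose that $h(\xi)>V_\xi(y_0)+\beta$ for some $\xi\in\Xi$. The triple $(\xi,\beta/4,2M+1/\ell)$ is a cap with center $y_0$, and its slope is independent of $s$. On $\{w_\xi<\beta/2\}$ we have $|u-y_0|\ge c\beta$. So the part of this set in $B_2$ has measure at most $C\omega(s)/\beta$, which contradicts \eqref{eq-fat} for small $s$.

\smallskip\noindent\textit{Step 4. Proof of $(iii)$.}
Testing \eqref{eq-chain} for $V$ with $\eta^p$ and using $\hy{V}$, we get
\[
\int\eta^p\rho^p\le C\int\eta^{p-1}\rho^{p-1}|\nabla\eta| .
\]
Hence $\int_{B_2}\rho^p\le C$ and $\int_{B_1}\rho^p\le C\int_{B_2}\rho^{p-1}$. Split the last integral between $\{w\le\sqrt\theta\}$ and $\{w>\sqrt\theta\}$. By H\"older's inequality, \eqref{eq-levels} and \eqref{eq-meas}, both parts tend to zero with $s$, at a rate depending only on the data.
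\end{proof}

\begin{remark}\label{rem-scale}
For every $\varepsilon_0>0$ there is $J$, depending only on $\varepsilon_0$ and the data, such that for each ball $B_R(x)\subseteq\Omega$ condition \eqref{eq-flat} holds for some $r=4^{-j}R$ with $1\le j\le J$. Indeed, the differences in \eqref{eq-flat} for these radii are nonnegative and $2M$-Lipschitz in $\xi$, and their sum is at most $C$. Any one of them which exceeds $\varepsilon_0$ at some point has integral over $\Xi$ bounded below in terms of $\varepsilon_0$ and the data.
\hfill$\lhd$
\end{remark}

Our first theorem uses the bounding function of Hartman's theory, namely $|y|^2/2$.

\begin{theorem}\label{th-small}
Assume $\hy{a}$, $\hy{f}$ and $\hy{p}$. Suppose that on $B_R(x)\subseteq\Omega$ the solution takes its values in a closed ball of radius $m$, where $bm\le\mu<\lambda$. Then
\[
\osc_{B_r(x)}u\le Cm\,(r/R)^\alpha\qquad\text{for }0<r\le R,
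\]
with $C,\alpha>0$ depending only on $n,N,p,\lambda,\Lambda,\mu$. In particular, $u$ is locally H\"older continuous in $B_R(x)$.
\end{theorem}

\begin{proof}
Let $y_1$ be the center of the ball. The map $\tilde u:=(u-y_1)/m$ solves \eqref{eq-sys} with $m^{2-p}a$ and $m^{1-p}f$ in place of $a$ and $f$. It satisfies $\hy{a}$, and $\hy{f}$ with $\mu$ in place of $b$. Moreover, $V(y)=|y|^2/2$ is a bounding function for $\tilde u$ on $B_R(x)$, with $\kappa=\lambda-\mu$ and $M=L=1$.

Choose $\beta$ with $(1-\ell)^2+2\beta\le(1-\ell/2)^2$. By Remark~\ref{rem-scale}, Lemma~\ref{lem-conc} applies to some ball $B_{4r}(x)\supseteq B_{4^{-J}R}(x)$. Property $(ii)$ with $\xi=-\ell y_0$ reads
\[
|\tilde u-\ell y_0|^2\le(1-\ell)^2|y_0|^2+2\beta\le(1-\ell/2)^2\qquad\text{in }B_{4r}(x).
\]
Thus on $B_{4^{-J}R}(x)$ the values of $u$ lie in a ball of radius $(1-\ell/2)m$. The hypothesis is preserved with the same $\mu$, and we iterate. The same estimate holds for every ball contained in $B_R(x)$, which gives the last assertion.
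\end{proof}

For a general bounding function we need a second hypothesis, which controls the derivative on small scales. We call it the \emph{Nagumo condition}:
\begin{itemize}[leftmargin=36pt,labelsep=10pt]
\item[$\hy{\mathrm N}$] there is $C_{\mathrm N}$ such that $\Theta(x,r)\le C_{\mathrm N}\Theta(x,R)$ whenever $0<r\le R$ and $u$ is continuous in $B_R(x)\subseteq\Omega$.
\end{itemize}
Nothing is required of balls which contain a discontinuity.

\begin{lemma}\label{lem-nag}
Assume $\hy{a}$, $\hy{f}$, $\hy{p}$ and $\hy{\mathrm N}$. For every $\delta>0$ there is $\beta>0$, depending only on $\delta,n,N,p,\lambda,\Lambda,b,C_{\mathrm N}$, with the following property. If $u$ is continuous in $B_r(x)\subseteq\Omega$ and $\Theta(x,r)\le\beta$, then $\osc_{B_{r/4}(x)}u\le\delta$.
\end{lemma}

\begin{proof}
We may assume $b\delta\le\lambda/2$. Here constants may also depend on $C_{\mathrm N}$. For every ball $B_s(x')\subseteq B_{r/2}(x)$ we have $\Theta(x',s)\le C_{\mathrm N}\Theta(x',r/2)\le C\beta$.

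Call $B_s(x')$ \emph{bad} if $B_{2s}(x')\subseteq B_{r/2}(x)$ and $\osc_{B_s(x')}u>\delta$. We claim that every bad ball $B_s(x')$ contains a point $x''$ such that $B_{s/2}(x'')$ is bad. Suppose not. Then $\osc_{B_{s/2}(x'')}u\le\delta$ for all $x''\in B_s(x')$. By Theorem~\ref{th-small}, there is a fixed $0<\sigma<1/2$ with $\osc_{B_{\sigma s}(x'')}u\le\delta/4$. By Poincar\'e's inequality,
\[
\bigl|(u)_{B_{\sigma s}(x'')}-(u)_{B_{2s}(x')}\bigr|\le C\sigma^{-n}\beta^{1/p}\le\delta/4
\]
if $\beta$ is small. Hence $|u-(u)_{B_{2s}(x')}|\le\delta/2$ in $B_s(x')$, and this ball is not bad. The claim follows.

If $B_{r/4}(x)$ were bad, there would be bad balls of arbitrarily small radius. This is impossible, since $u$ is uniformly continuous on $B_{r/2}(x)$.
\end{proof}

Putting the bounding function and the Nagumo condition together, we reach the main theorem.

\begin{theorem}\label{th-main}
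Assume $\hy{a}$, $\hy{f}$, $\hy{p}$, $\hy{V}$ and $\hy{\mathrm N}$. Then $u$ is continuous in $\Omega$, and
\begin{equation}\label{eq-holder}
\osc_{B_r(x)}u\le C(r/R)^\alpha\qquad\text{whenever }0<r\le R\text{ and }B_R(x)\subseteq\Omega,
\end{equation}
with $C,\alpha>0$ depending only on the data and on $C_{\mathrm N}$.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the set of points having no neighborhood in which $u$ agrees almost everywhere with a continuous map. It is closed in $\Omega$, and we take $u$ continuous in $\Omega\setminus\Sigma$. Suppose, by contradiction, that $\Sigma\ne\emptyset$.

\smallskip\noindent\textit{Step 1. Choice of a singular point.}
Set
\[
h_0(x,\xi):=\lim_{r\to0}h(\xi;B_r(x)),\qquad H(x):=\int_\Xi h_0(x,\xi)\,\mathrm d\xi .
\]
The limit is uniform in $\xi$, and $H$ is bounded and upper semicontinuous. Since $\Sigma$ is locally compact, Baire's theorem provides a point $x_0\in\Sigma$ at which the restriction of $H$ to $\Sigma$ is continuous.

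Let $x\to x_0$ with $x\in\Sigma$, and let $r\to0$, with no relation between the two limits. Since $B_r(x)\subseteq B_{r+|x-x_0|}(x_0)$, we have $h(\xi;B_r(x))\le h_0(x_0,\xi)+o(1)$ uniformly in $\xi$. On the other hand,
\[
\int_\Xi h(\xi;B_r(x))\,\mathrm d\xi\ge H(x)=H(x_0)+o(1).
\]
So $h(\cdot\,;B_r(x))\to h_0(x_0,\cdot)$ in $L^1(\Xi)$. The convergence is uniform, because these functions are $M$-Lipschitz.

In particular, the left-hand side of \eqref{eq-flat} tends to zero uniformly, and Lemma~\ref{lem-conc} applies with $\beta\to0$. Call $y_0(x,r)$ the point it provides. By $(ii)$, $V_\xi(y_0(x,r))\to h_0(x_0,\xi)$ for every $\xi\in\Xi$. Subtracting the same relation for $\xi=0$, we see that $y_0(x,r)$ converges to some $y_*\in\R^N$. Then $(i)$ and $(iii)$ give
\begin{equation}\label{eq-lim}
(|u-y_*|)_{B_r(x)}\to0\quad\text{and}\quad\Theta(x,r)\to0,\qquad\text{as }\Sigma\ni x\to x_0\text{ and }r\to0 .
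\end{equation}

\smallskip\noindent\textit{Step 2. The solution has a limit at $x_0$.}
By \eqref{eq-lim}, $u(x)\to y_*$ as $x\to x_0$ through Lebesgue points of $u$ lying in $\Sigma$.

Now let $x\to x_0$ with $x\notin\Sigma$. Let $x'\in\Sigma$ be a nearest point to $x$, and put $d:=|x-x'|$. Then $x'\to x_0$ and $d\to0$, and $u$ is continuous in $B_d(x)\subseteq B_{2d}(x')$. Applying \eqref{eq-lim} to $B_{2d}(x')$, we find
\[
\Theta(x,d)\to0,\qquad(|u-y_*|)_{B_{d/4}(x)}\to0 .
\]
Lemma~\ref{lem-nag} gives $\osc_{B_{d/4}(x)}u\to0$, and therefore $u(x)\to y_*$.

\smallskip\noindent\textit{Step 3. Conclusion.}
By Step 2, almost everywhere near $x_0$ the values of $u$ lie in a ball of radius $m$ with $bm\le\lambda/2$. By Theorem~\ref{th-small}, $u$ is continuous in a neighborhood of $x_0$. This contradicts $x_0\in\Sigma$, so $\Sigma=\emptyset$.

Finally, let $B_R(x)\subseteq\Omega$. Fix $\delta>0$ with $b\delta\le\lambda/2$, and take $\beta$ from Lemma~\ref{lem-nag}. Remark~\ref{rem-scale} and Lemma~\ref{lem-conc} give a radius $r'\in[4^{-J}R,R]$ with $\Theta(x,r')\le\beta$. Hence $\osc_{B_{r'/4}(x)}u\le\delta$, and \eqref{eq-holder} follows from Theorem~\ref{th-small} and $|u|\le M$.
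\end{proof}

\begin{remark}
Condition $\hy{\mathrm N}$ cannot be dropped. For $p=2$ and $n\ge3$, Struwe \cite{St} constructed a bounded discontinuous solution of a diagonal system with quadratic growth which satisfies a one-sided condition, so that $|y|^2/2$ is a bounding function.
\hfill$\lhd$
\end{remark}

\section{Applications}\label{sec-3}

We apply Theorem~\ref{th-main} to maps between manifolds in Section~\ref{sec-3.1}, and Theorem~\ref{th-small} to systems with measurable coefficients in Section~\ref{sec-3.2}.

\subsection{Harmonic and $p$-harmonic maps}\label{sec-3.1}

Let $(\cM,g)$ and $\cN$ be smooth Riemannian manifolds without boundary, with $\dim\cM=n\ge2$. Embed $\cN$ isometrically in $\R^N$, and let $\mathrm{II}$ be its second fundamental form. A map $u\in W^{1,p}_{\rm loc}(\cM,\cN)$ is \emph{weakly $p$-harmonic} if, in local coordinates on $\cM$, it solves \eqref{eq-sys} with
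\begin{equation}\label{eq-pharm}
a=\sqrt{\det g}\;|\mathrm du|_g^{p-2}\,(g^{jk}),\qquad f=\sqrt{\det g}\;|\mathrm du|_g^{p-2}\,g^{jk}\,\mathrm{II}(u)(\partial_ju,\partial_ku).
\end{equation}
We use two classical facts.
\begin{itemize}[leftmargin=36pt,labelsep=10pt]
\item[$(F_1)$] A locally H\"older continuous weakly $p$-harmonic map has a locally H\"older continuous gradient \cite{HL,Lu,To}. If $p=2$, it is smooth \cite{He}.
\item[$(F_2)$] If the $p$-energy of a map is stationary under compactly supported variations of the domain, then the $p$-energy on geodesic balls of radius $r$ about a fixed point, multiplied by $e^{Cr}r^{p-n}$, is nondecreasing for small $r$. The constant and the admissible radii depend only on $n$, $p$ and the local geometry of $\cM$. In Euclidean domains $C=0$ and all radii are admissible (see \cite{HL,Li}).
\end{itemize}

\begin{theorem}\label{th-maps}
Let $K\subseteq\cN$ be a compact convex supporting set.
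\begin{itemize}[leftmargin=28pt,labelsep=10pt]
\item[$(i)$] Every weakly harmonic map $u\colon\cM\to\cN$ with values in $K$ is smooth.
\item[$(ii)$] If $(n-1)|p-2|<p$, every weakly $p$-harmonic map $u\colon\cM\to\cN$ with values in $K$ has a locally H\"older continuous gradient.
\end{itemize}
In both cases $u$ satisfies local H\"older estimates with constants independent of $u$, and $u$ is constant if $\cM=\R^n$.
\end{theorem}

\begin{proof}
For $p=2$ condition $\hy{p}$ holds in every dimension, so we treat both cases together. We work in a small, relatively compact coordinate ball $\Omega$. There \eqref{eq-pharm} satisfies $\hy{a}$ and $\hy{f}$, with constants independent of $u$.

Let $V_0$ be strictly convex near $K$, and let $V\in\mathcal C^2(\R^N)$ agree with $V_0$ on a neighborhood of $K$ in $\cN$. For $y\in K$ and $X\in T_y\cN$,
\[
\langle V''(y)X,X\rangle+\langle V'(y),\mathrm{II}(y)(X,X)\rangle=\mathrm{Hess}_{\cN}V_0(X,X)\ge c|X|^2 .
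\]
Therefore $\cL V\ge\kappa\rho^p$, which is $\hy{V}$.

To check $\hy{\mathrm N}$, suppose that $u$ is continuous in a ball $B\subseteq\Omega$. By Theorem~\ref{th-small} and $(F_1)$, $u$ is of class $\mathcal C^1$ in $B$. Regard $f$ as a given continuous function. On each ball compactly contained in $B$, the map $u$ is a critical point of the convex functional
\[
v\mapsto\frac1p\int|\mathrm dv|_g^p\,\mathrm{dvol}_g+\int\langle f,v\rangle\,\mathrm dx
\]
on $\R^N$-valued maps. So it minimizes this functional under compactly supported perturbations. Compare $u$ with $u\circ\Phi_s$, where $\Phi_s$ is the flow of a smooth compactly supported vector field $X$. Both terms are differentiable at $s=0$. The derivative of the second is $\int\langle f,\mathrm du(X)\rangle\,\mathrm dx=0$, because $f$ is normal to $\cN$. Hence the $p$-energy is stationary in $B$. Since geodesic balls and coordinate balls are comparable, $(F_2)$ gives $\hy{\mathrm N}$, with a constant independent of $u$ and $B$.

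Theorem~\ref{th-main} now yields \eqref{eq-holder}, and $(F_1)$ gives the stated regularity. If $\cM=\R^n$, we may take $\Omega=\R^n$ and let $R\to\infty$ in \eqref{eq-holder}.
\end{proof}

On a closed regular ball the squared distance from the center is strictly convex. So $(ii)$ extends the regularity theorem of \cite{HKW} to weakly $p$-harmonic maps in the range \eqref{eq-range}. Another consequence is the following.

\begin{corollary}
Let $\cN$ be complete and noncompact, with positive sectional curvature. Then every weakly harmonic map into $\cN$ with locally bounded image is smooth.
\end{corollary}

\begin{proof}
By a theorem of Greene and Wu \cite{GW}, such a manifold carries a smooth strictly convex exhaustion function. Hence all its compact subsets are convex supporting.
\end{proof}

\begin{example}\label{ex-par}
On the paraboloid $y_3=y_1^2+y_2^2$ the height $y_3$ is strictly convex, so Theorem~\ref{th-maps} applies to every compact subset $K$. On the other hand, the geodesics of this surface which are not meridians intersect themselves. Suppose that $K$ contains a geodesic loop based at $y_0$. Along the loop, a strictly convex function takes values smaller than its value at $y_0$. Thus no strictly convex function on $K$ has its minimum at $y_0$, and the family of functions described in the introduction does not exist.
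\hfill$\lhd$
\end{example}

\subsection{Systems with measurable coefficients}\label{sec-3.2}

We return to \eqref{eq-intro}, the elliptic analogue of the equations studied in \cite{FZ}. We assume that $A$ and $f$ are Borel functions with
\[
\lambda|\zeta|^{p-2}\le A(x,y,\zeta)\le\Lambda|\zeta|^{p-2}\quad(\zeta\ne0),\qquad|f(x,y,\zeta)|\le b|\zeta|^p ,
\]
and that $A(x,y,\zeta)\zeta$ is defined to be zero for $\zeta=0$. No continuity or monotonicity is required.

\begin{theorem}\label{th-sys}
Let $(n-1)|p-2|<p$, and let $u\in W^{1,p}_{\rm loc}(\Omega,\R^N)$ be a weak solution of \eqref{eq-intro}. Suppose that one of the following holds:
\begin{itemize}[leftmargin=28pt,labelsep=10pt]
\item[$(i)$] $u$ is bounded and $b\|u\|_\infty<\lambda$;
\item[$(ii)$] $f=0$.
\end{itemize}
Then $u$ is locally H\"older continuous in $\Omega$. In particular, this holds for vector-valued local minimizers of $\int a_0(x)|\nabla u|^p\,\mathrm dx$, where $a_0$ is measurable and $\lambda\le a_0\le\Lambda$.
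\end{theorem}

\begin{proof}
Case $(i)$ is Theorem~\ref{th-small}. Case $(ii)$ is the same theorem with $b=0$, once $u$ is known to be locally bounded. This is classical (cf.~\cite{Me}), and we recall the argument. For $k>0$ and $q\ge0$ let $F:=\min\{|u|,k\}^q$, and test with $\eta^pFu$. The term containing $\nabla F$ is nonnegative, because $A$ is a scalar. Hence
\[
\int\eta^pF\rho^p\le C\int F|u|^p|\nabla\eta|^p,
\]
with $C$ independent of $k$ and $q$. Since $|\nabla(F^{1/p}|u|)|\le(1+q/p)F^{1/p}\rho$, Moser's iteration gives a local bound for $|u|$.
\end{proof}

\begin{remark}
The inequality in $(i)$ is optimal for $p<n$. The discontinuous map $u(x)=x/|x|$ solves $\dv(|\nabla u|^{p-2}\nabla u)=-|\nabla u|^pu$, with $b\|u\|_\infty=\lambda=1$.
\hfill$\lhd$
\end{remark}

\begin{remark}
For $n\ge3$, condition \eqref{eq-range} reads
\[
2-\frac2n<p<2+\frac2{n-2}.
\]
It does not involve $N$ or the ratio $\Lambda/\lambda$. It enters only in Step~1 of Lemma~\ref{lem-conc}, where a cap of slope $t$ occupies a set of measure at least $ct^\gamma$, while there may be only about $1/t$ disjoint caps of that slope. For $p>n$ continuity follows from the Sobolev embedding. For the remaining exponents $p\le n$, our argument gives neither Theorem~\ref{th-maps}$(ii)$ nor Theorem~\ref{th-sys}.
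\hfill$\lhd$
\end{remark}

\appendix

\section{Maximum points of tilted functions}\label{app-A}

The argument below uses only the compactness of $E$ and the continuity of $V$. As in \cite{MVV}, we vary one coordinate of $\xi$ at a time.

\begin{proof}[Proof of Lemma~\ref{lem-iso}]
Let $q$ be the center of $Q$. For $i=1,\dots,N$ define
\[
h_Q(\xi):=\max_{E\cap\overline Q}V_\xi,\qquad
h_i^\pm(\xi):=\max\bigl\{V_\xi(y)\colon y\in E,\ \pm(y_i-q_i)\ge3s/2\bigr\},
\]
and disregard those $h_i^\pm$ for which the set is empty. Increase $\xi_i$ by $\tau>0$, keeping the other coordinates fixed. Then $h_Q$ increases by at most $\tau(q_i+s/2)$, while $h_i^+$ increases by at least $\tau(q_i+3s/2)$. So $h_i^+-h_Q$ increases by at least $\tau s$. In the same way, $h_i^--h_Q$ decreases by at least $\tau s$.

It follows that each of the sets
\[
Z_i^\pm:=\{\xi\in\Xi\colon-2\varepsilon<h_i^\pm(\xi)-h_Q(\xi)\le0\}
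\]
meets every line parallel to the $i$-th axis in an interval of length at most $2\varepsilon/s$. By Fubini's theorem, their union has measure at most
\[
2N\,\frac{\varepsilon}{s\ell}\,|\Xi|=\frac{\nu(Q)}2\,|\Xi| .
\]
Hence there is $\xi\in\Xi$, outside this union, with $\nabla h(\xi)\in Q$. For this $\xi$ we have $h_i^\pm(\xi)\le h(\xi)=h_Q(\xi)$, and therefore $h_i^\pm(\xi)\le h(\xi)-2\varepsilon$ for all indices and signs. Thus every $y\in E$ with $V_\xi(y)>h(\xi)-2\varepsilon$ lies in $3Q$. Since $3Q$ is contained in the ball of center $q$ and radius $2Ns$, the last assertion follows.
\end{proof}

\end{document}
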